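\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Big Cohen-Macaulay algebras from complete intersections]
{Weakly functorial big Cohen-Macaulay algebras from complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the theorem of Heitmann and Ma on weakly
functorial big Cohen-Macaulay algebras in mixed characteristic, with no
restriction on the height of the prime. The vanishing conjecture for maps of
Tor follows. No result about perfectoid spaces or prisms is used. In
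particular, the case of Andr\'e's flatness lemma that we need is proved by
writing down one explicit complete intersection and iterating.
\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

Let $(R,\m)$ be a Noetherian local ring. An $R$-algebra $B$ is a {\it balanced
big Cohen-Macaulay algebra} if each system of parameters of $R$ is a regular
sequence on $B$; this includes the condition $B\neq\m B$. Andr\'e \cite{AndDSC}
constructed such algebras in mixed characteristic when he proved the direct
summand conjecture. Heitmann and Ma \cite[Theorem 3.1]{HM} then showed that
they can be chosen compatibly for a complete local domain $R$ and a quotient
$R/Q$, provided that both have mixed characteristic, $Q$ is a prime of height
one, and the residue field is algebraically closed. Weak functoriality in
general was obtained by Andr\'e \cite{AndWF}, and it also follows from Bhatt's
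theorem on absolute integral closures \cite{BhaCM}. All of these proofs rest on
perfectoid or prismatic theory.

Our aim is to prove the theorem of Heitmann and Ma, in the following stronger
form, using only textbook commutative algebra.

\begin{theorem}[=Theorem \ref{thm-main}]\label{thm-intro1}
Let $R$ be a complete local domain of mixed characteristic $(0,p)$ with perfect
residue field, and let $Q$ be a prime of $R$ with $p\notin Q$. Then there are
balanced big Cohen-Macaulay algebras $B$ for $R$ and $C$ for $R/Q$ that fit into
a commutative square of rings
\[\xymatrix{R\ar[r]\ar[d]&R/Q\ar[d]\\ B\ar[r]&C.}\]
\end{theorem}

The shortest earlier route to big Cohen-Macaulay algebras that we know is Ma's
note \cite{MaNote}, which develops an idea of \cite{AndWF}; see also
\cite{Dos}. It does without almost purity, but it quotes Andr\'e's {\it
flatness lemma}, which adjoins $p$-power roots of given elements to a perfectoid
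ring, flatly modulo $p$, while keeping the ring perfectoid. The difficulty lies
in that lemma. Its proofs in \cite{AndDSC}, \cite{BhaDSC} and
\cite[Theorem 2.3.4]{CS} use rational localizations and the perfectoid
approximation lemma, and the proof in \cite[Theorem 7.14]{BS} uses prismatic
cohomology.

We replace it by a one-line identity. Suppose that $\pi^p=p$ and that we wish
to impose an equation $f=0$, where $f=F^p-pG$. We introduce a variable $Y$ and
impose instead
\[F=\pi Y,\qquad Y^p=G.\]
Then $f=\pi^pY^p-pG=0$. One variable and one equation have been added, so a
complete intersection stays a complete intersection, and $F$ has become
divisible by $\pi$. This is Lemma \ref{lem-key}. Repeating it proves the case
of the flatness lemma that we need.

As far as we know, this argument is new. It has precedents: \v{C}esnavi\v{c}ius
and Scholze \cite{CS}, following Gabber and Ramero, showed by perfectoid methods
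that Andr\'e's extension can be made ind-syntomic; relations like $Y^p=G$ occur
in the prismatic envelopes of \cite{BS}; and the property that the iteration
achieves is root closedness in the sense of Roberts \cite{Rob}. The ideas in
Section 3 are not ours. Killing all $p$-power roots of some parameters and then
using reducedness comes from \cite{AndWF} and \cite{MaNote}. Localizing a
countable product is Gabber's trick \cite{Gab}. Lemma \ref{lem-solid} is a
version of an argument in \cite[\S2.5]{AndWF}, credited there to Gabber and based
on Hochster's solid modules \cite{Hoc}. We prove each of these steps in full.

Since $Q$ may have any height, the main application of \cite{HM} follows without
the reduction to height one by Rees algebras that is used there.

\begin{theorem}[=Theorem \ref{thm-tor}]\label{thm-intro2}
Let $A\to S$ be a local map of regular local rings of mixed characteristic that
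factors through a module-finite torsion-free extension $R$ of $A$. Then
$\Tor_i^A(M,R)\to\Tor_i^A(M,S)$ is zero for every $A$-module $M$ and every
$i\geq1$.
\end{theorem}

Section 2 contains the construction with complete intersections. Theorem
\ref{thm-intro1} is deduced from it in Section 3, and Theorem \ref{thm-intro2}
in Section 4. Local rings are Noetherian throughout.

\subsection{Regular sequences}
A sequence $a_1,\dots,a_r$ is {\it weakly regular} on a ring $B$ if each $a_i$
is a nonzerodivisor on $B/(a_1,\dots,a_{i-1})B$. It is {\it regular} if in
addition $B\ne(a_1,\dots,a_r)B$. We use the following standard facts, in which
$B$ need not be Noetherian.
\begin{enumerate}
\item[(R1)] Weak regularity passes to products, localizations and direct limits.
\item[(R2)] If $a_1^{e_1},\dots,a_r^{e_r}$ is regular, with all $e_i\ge1$, then
so is $a_1,\dots,a_r$ \cite[Tag 07DV]{Stacks}.
\item[(R3)] If $a_0,a_1,\dots,a_r$ is regular on $B$, then $a_0$ is a
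nonzerodivisor on $B/(a_1,\dots,a_r)B$. Indeed, the relations on a regular
sequence are generated by the Koszul relations.
\item[(R4)] If one system of parameters of a local ring $(R,\m)$ is regular on an
$R$-algebra $B$, then the $\m$-adic completion of $B$ is a balanced big
Cohen-Macaulay algebra \cite[Corollary 8.5.3]{BH}.
\end{enumerate}

\subsection{\texorpdfstring{$\pi$}{pi}-perfect rings}
Let $B$ be a ring with a chosen element $\pi$ such that $\pi^p=p$. We call $B$
{\it $\pi$-perfect} if the ring homomorphism
\[B/\pi B\to B/pB,\qquad b\mapsto b^p\]
is bijective. This is the Frobenius condition from the definition of an integral
perfectoid algebra; we do not ask for completeness. We say that $a\in B$ {\it has
roots} if there are elements $a^{1/p^j}\in B$, for $j\geq 0$, with $a^{1/p^0}=a$
and $(a^{1/p^{j+1}})^p=a^{1/p^j}$. In that case we fix one such system.

\begin{lemma}\label{lem-perfect}
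Let $B$ be $\pi$-perfect.
\begin{enumerate}
\item Products of copies of $B$, and localizations of $B$, are $\pi$-perfect.
\item If $a_1,\dots,a_h$ have roots and $I$ is generated by all the
$a_i^{1/p^j}$, then $B/I$ is $\pi$-perfect.
\item If $B$ is $p$-torsion free, then $T=B/\bigcap_Np^NB$ is $p$-torsion free,
$\pi$-perfect and reduced, and $T/pT=B/pB$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The case of products is clear. For a localization $U^{-1}B$, surjectivity
follows from $b/u=bu^{p-1}/u^p$. If $(b/u)^p\in pU^{-1}B$, then $(u'b)^p\in pB$
for some $u'\in U$, so $u'b\in\pi B$. This gives injectivity.

(2) The isomorphism $B/\pi B\to B/pB$ sends $a_i^{1/p^{j+1}}$ to $a_i^{1/p^j}$,
so it carries the image of $I$ onto the image of $I$.

(3) We have $T/pT=B/pB$ and $T/\pi T=B/\pi B$, so $T$ is $\pi$-perfect. If
$pb\in p^{N+1}B$ then $b\in p^NB$, so $T$ is $p$-torsion free. Let $b\in T$ with
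$b^p=0$. Then $b=\pi b_1$, and $pb_1^p=0$ forces $b_1^p=0$. Repeating, we get
$b\in\bigcap_N\pi^NT=\bigcap_Np^NT=0$. Hence $T$ is reduced.
\end{proof}

\section{Construction of \texorpdfstring{$\pi$}{pi}-perfect algebras from
complete intersections}

\noindent\textbf{Notations}: In this section $k$ is a perfect field of
characteristic $p$ and $A=W(k)[[z_1,\dots,z_n]]$. We put $A[\pi]=A[X]/(X^p-p)$,
where $\pi$ is the class of $X$. This is a regular local ring of dimension $n+1$.
By a {\it finite complete intersection} we mean a nonzero module-finite
$A[\pi]$-algebra that can be presented as
\[D=A[\pi][t_1,\dots,t_r]/(f_1,\dots,f_r)\qquad(r\geq0),\]
with as many equations as variables. If $D$ is one, then so is $D[t]/(t^p-a)$ for
any $a\in D$.

\begin{lemma}\label{lem-ci}
Every system of parameters $\underline{x}$ of $A$ is regular on every finite
complete intersection $D$.
\end{lemma}
\begin{proof}
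Let $\n$ be a maximal ideal of $A[\pi][t_1,\dots,t_r]$ containing the $f_i$. As
$D$ is module-finite, $\n$ lies over the maximal ideal of $A[\pi]$. So
$A[\pi][t_1,\dots,t_r]_\n$ is regular of dimension $r+n+1$. Since
$D/(\underline{x})D$ is Artinian, $f_1,\dots,f_r,\underline{x}$ is a system of
parameters of this ring, hence a regular sequence. Thus $\underline{x}$ is
regular on each $D_\n$, and therefore on the nonzero ring $D$.
\end{proof}

The whole paper depends on the next lemma.

\begin{lemma}\label{lem-key}
For every finite complete intersection $D$ there is an $A[\pi]$-algebra map
$D\to D'$ to a finite complete intersection such that, for all $b\in D$:
\begin{enumerate}
\item the image of $b$ in $D'/pD'$ is a $p$-th power;
\item if $b^p\in pD$, then the image of $b$ in $D'$ lies in $\pi D'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $D=E/(f_1,\dots,f_r)$ with $E=A[\pi][t_1,\dots,t_r]$. Let $w_1,\dots,w_m$
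be the list $\pi,z_1,\dots,z_n,t_1,\dots,t_r$, and set
\[E'=E[u_1,\dots,u_m]/(u_1^p-w_1,\dots,u_m^p-w_m).\]
This is a finite free extension of $E$, so $E/pE\subseteq E'/pE'$. Consider
\[\Lambda=k[[X,\underline{z}]][\underline{t}]\ \subseteq\
\Lambda'=k[[X^{1/p},\underline{z}^{1/p}]][\underline{t}^{1/p}].\]
With $X$ corresponding to $\pi$, we have $E/pE=\Lambda/(X^p)$,
$E'/pE'=\Lambda'/(X^p)$ and $E'/\pi E'=\Lambda'/(X)$. Because $k$ is perfect,
Frobenius maps $\Lambda'$ isomorphically onto $\Lambda$. Therefore $e\mapsto e^p$
defines an isomorphism
\[\varphi\colon E'/\pi E'\xrightarrow{\ \sim\ }E/pE\subseteq E'/pE'.\]
In particular we can write $f_i=F_i^p-pG_i$ with $F_i,G_i\in E'$, and then
$\varphi$ induces
\begin{equation}\label{eq-frob}
E'/(\pi,F_1,\dots,F_r)\xrightarrow{\ \sim\ }E/(p,f_1,\dots,f_r)=D/pD.
\end{equation}
Define
\[D'=E'[Y_1,\dots,Y_r]\big/\big(F_i-\pi Y_i,\ Y_i^p-G_i\ :\ 1\le i\le r\big).\]
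In $D'$ we have $f_i=(\pi Y_i)^p-pY_i^p=0$, so $E\to D'$ factors through $D$.

We check that $D'$ is a finite complete intersection. Over $A[\pi]$ it is
presented by the $r+m+r$ variables $\underline{t},\underline{u},\underline{Y}$
and by $m+2r$ equations. The monic equations for the $u_j$ and the $Y_i$ make it
module-finite over $E$, hence over $D$, hence over $A[\pi]$. Finally,
\[D'/\pi D'=\big(E'/(\pi,F_1,\dots,F_r)\big)[Y_1,\dots,Y_r]\big/
(Y_1^p-G_1,\dots,Y_r^p-G_r)\]
is free of rank $p^r$ over the ring in (\ref{eq-frob}), and $D/pD\neq0$ by
Nakayama's lemma. So $D'\neq0$.

Now lift $b\in D$ to $e\in E$. Since $\varphi$ is onto $E/pE$, the element $e$ is
a $p$-th power modulo $pE'$, which proves (1). If $b^p\in pD$, then
(\ref{eq-frob}) sends the class of $e$ to zero, so $e\in(\pi,F_1,\dots,F_r)E'$.
As $F_i=\pi Y_i$ in $D'$, this proves (2).
\end{proof}

Iteration gives our substitute for Andr\'e's flatness lemma.

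\begin{lemma}\label{lem-tower}
Given $a_1,\dots,a_l\in A[\pi]$, there is a $\pi$-perfect $A[\pi]$-algebra
$A_\infty$ in which every $a_i$ has roots and on which every system of parameters
of $A$ is regular.
\end{lemma}
\begin{proof}
Start with $D_0=A[\pi]$. Suppose we have a finite complete intersection $D_j$
with chosen elements $a_i^{1/p^j}$. Let $D_{j+1}$ be the result of applying Lemma
\ref{lem-key} to the finite complete intersection
\[D_j[v_1,\dots,v_l]/(v_1^p-a_1^{1/p^j},\dots,v_l^p-a_l^{1/p^j}),\]
and let $a_i^{1/p^{j+1}}$ be the image of $v_i$. Put $A_\infty=\varinjlim D_j$.
The map $A_\infty/\pi A_\infty\to A_\infty/pA_\infty$ is surjective by Lemma
\ref{lem-key}(1) and injective by Lemma \ref{lem-key}(2). A system of parameters
$\underline{x}$ of $A$ is weakly regular on $A_\infty$ by Lemma \ref{lem-ci} and
(R1). Also $1\notin(\underline{x})A_\infty$, because $1\notin(\underline{x})D_j$
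for every $j$.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm-main}
Let $(R,\m,k)$ be a complete local domain of mixed characteristic $(0,p)$ with
$k$ perfect, and let $Q$ be a prime of $R$ with $p\notin Q$. Then there are
balanced big Cohen-Macaulay algebras $B$ for $R$ and $C$ for $R/Q$ that fit into
a commutative square of rings
\[\xymatrix{R\ar[r]\ar[d]&R/Q\ar[d]\\ B\ar[r]&C.}\]
\end{theorem}

We will write $R$ as a quotient of $A$ and carry $A_\infty$ along the two
surjections $A\to R\to R/Q$. The same construction, Lemma \ref{lem-quotient},
serves for both. The first lemma ensures that it does not collapse.

\begin{lemma}\label{lem-solid}
Let $(R,\m,k)$ be a complete local domain and $B$ an $R$-algebra on which some
system of parameters is regular. If $Q$ is a prime of $R$ and
$g\in R\setminus Q$, then $g\notin\m^NB+\sqrt{QB}$ for some $N$.
\end{lemma}
\begin{proof}
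Let $y_1,\dots,y_d$ be the system of parameters. Since it is regular on $B$, the
transition maps in $H^d_\m(B)=\varinjlim_j B/(y_1^j,\dots,y_d^j)B$ are injective,
so $H^d_\m(B)\neq0$. Write $(-)^\vee$ for the Matlis dual. The module $H^d_\m(R)$
is Artinian and divisible, so $\omega=H^d_\m(R)^\vee$ is finitely generated and
torsion-free. We have
\[\Hom_R(B,\omega)=(B\otimes_RH^d_\m(R))^\vee=H^d_\m(B)^\vee\neq0.\]
Hence $B$ maps onto a nonzero finitely generated torsion-free $R$-module $M$.

Choose a local map $R\to V$ with kernel $Q$, where $V$ is a discrete valuation
ring with uniformizer $v$. (Take $V$ dominating $R/Q$, or $V=k[[v]]$ if $Q=\m$.)
By Nakayama's lemma $M_Q/QM_Q\neq0$. So the finitely generated $V$-module
$M\otimes_RV$ has positive rank, and it maps onto $V$. Thus $B_V=B\otimes_RV$
admits a $V$-linear surjection onto $V$, and it follows that
\begin{equation}\label{eq-solid}
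v^eB_V\neq v^{e+1}B_V\quad\text{for all }e\geq0.
\end{equation}
Write $gV=v^aV$ and suppose that $g\in\m^{a+1}B+\sqrt{QB}$. Then $v^a(1-vb)$ is
nilpotent for some $b\in B_V$. Expanding an equation $v^{ae}(1-vb)^e=0$ gives
$v^{ae}\in v^{ae+1}B_V$, contrary to (\ref{eq-solid}).
\end{proof}

\begin{lemma}\label{lem-quotient}
Let $(R,\m)$ be a complete local domain with system of parameters
$p,x_1,\dots,x_s$. Let $Q$ be a prime containing $x_1,\dots,x_h$, and let
$g\in R\setminus Q$ satisfy $gQ\subseteq\sqrt{(x_1,\dots,x_h)}$. Suppose that $B$
is a $\pi$-perfect $R$-algebra on which $p,x_1,\dots,x_s$ is regular and in which
$g,x_1,\dots,x_h$ have roots. Then there is a $\pi$-perfect $B$-algebra $C$ such
that $QC=0$ and $p,x_{h+1},\dots,x_s$ is regular on $C$.
\end{lemma}
\begin{proof}
Write $\underline{y}$ for the sequence $p,x_{h+1},\dots,x_s$. Let
$I_j=(x_1^{1/p^j},\dots,x_h^{1/p^j})B$ and $I=\bigcup_jI_j$. By (R2), the
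sequence
\[p,\ x_1^{1/p^j},\dots,x_h^{1/p^j},\ x_{h+1},\dots,x_s\]
is regular on $B$. Together with (R3), this shows that $\underline{y}$ is regular
on $B/I_j$. By (R1) it is weakly regular on $B/I$. Put
\[T=B\Big/\bigcap_N(I+p^NB).\]
By Lemma \ref{lem-perfect}(2) and (3), $T$ is $\pi$-perfect and reduced, and
$\underline{y}$ is weakly regular on $T$.

Let $q\in Q$. The image of $gq$ in $T$ is nilpotent, hence zero. So
$(g^{1/p^j}q)^{p^j}=gq^{p^j}=0$ in $T$, and therefore $g^{1/p^j}q=0$ in $T$ for
every $j$. Let $B$ act diagonally on $\prod_{j\geq0}T$, and set
\[\gamma=(g,g^{1/p},g^{1/p^2},\dots),\qquad
C=\Big(\prod_{j\geq0}T\Big)[1/\gamma].\]
Since $\gamma Q=0$, we have $QC=0$. By Lemma \ref{lem-perfect}(1) and (R1), $C$
is $\pi$-perfect and $\underline{y}$ is weakly regular on $C$.

It remains to see that $C\neq(\underline{y})C$. Otherwise
$\gamma^e\in(\underline{y})\prod_jT$ for some $e$. The $j$-th coordinate gives
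$(g^{1/p^j})^e\in\m T$, so $g^e\in\m^{p^j}T$ for every $j$. For each $N$, the
kernel of $B\to T$ lies in $I+p^NB\subseteq\sqrt{QB}+\m^NB$. Hence
$g^e\in\m^NB+\sqrt{QB}$ for all $N$. As $g^e\notin Q$, this contradicts Lemma
\ref{lem-solid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Cohen's structure theorem, $R=A/P$ and $R/Q=A/P'$ for primes $P\subseteq P'$
of some $A=W(k)[[z_1,\dots,z_n]]$. Let $c\leq c'$ be their heights. Since
$p\notin P'$, the ideals $P+pA$ and $P'+pA$ have heights at least $c+1$ and
$c'+1$. So prime avoidance gives a system of parameters $p,x_1,\dots,x_n$ of $A$
with
\[x_1,\dots,x_c\in P\qquad\text{and}\qquad x_1,\dots,x_{c'}\in P'.\]
Then $p,x_{c+1},\dots,x_n$ is a system of parameters of $R$, and
$p,x_{c'+1},\dots,x_n$ is one of $R/Q$. Comparing heights, $P$ is a minimal prime
of $(x_1,\dots,x_c)$ and $P'$ is a minimal prime of $(x_1,\dots,x_{c'})$. Taking
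elements that lie in all the other minimal primes, we find $g\notin P$ and
$g'\notin P'$ with
\[gP\subseteq\sqrt{(x_1,\dots,x_c)}\qquad\text{and}\qquad
g'P'\subseteq\sqrt{(x_1,\dots,x_{c'})}.\]

Let $A_\infty$ be given by Lemma \ref{lem-tower} for the elements
$g,g',x_1,\dots,x_{c'}$. Apply Lemma \ref{lem-quotient} to the ring $A$, the
prime $P$, the element $g$ and the algebra $A_\infty$. We obtain a $\pi$-perfect
$A_\infty$-algebra $B_0$ which is an $R$-algebra and on which
$p,x_{c+1},\dots,x_n$ is regular. The elements $g',x_{c+1},\dots,x_{c'}$ have
roots in $B_0$, and $g'Q\subseteq\sqrt{(x_{c+1},\dots,x_{c'})R}$. So Lemma
\ref{lem-quotient} applies again, to $R$, $Q$, $g'$ and $B_0$. It yields a
$B_0$-algebra $C_0$ with $QC_0=0$ on which $p,x_{c'+1},\dots,x_n$ is regular.

Let $B\to C$ be the $\m$-adic completion of the $R$-algebra map $B_0\to C_0$. By
(R4), $B$ and $C$ are balanced big Cohen-Macaulay algebras for $R$ and $R/Q$.
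\end{proof}

\begin{remark}\label{rem-charp}
The conclusion also holds when $p\in Q$, a case first proved in \cite{AndWF}, and
the argument needs only a small change. Take $c'=\operatorname{ht}P'-1$, choose
the $x_i$ and $g$ as before, and choose $g'\notin P'$ with
$g'P'\subseteq\sqrt{(p,x_1,\dots,x_{c'})}$. Add $\pi$ to the list of elements in
Lemma \ref{lem-tower}, and construct $B_0$ as before. Let $I\subseteq\sqrt{QB_0}$
be generated by the roots of $\pi,x_{c+1},\dots,x_{c'}$, and put $T=B_0/I$. This
ring is $\pi$-perfect with $\pi=0$, so it is reduced. By (R2) and (R1),
$\underline{y}=x_{c'+1},\dots,x_n$ is weakly regular on $T$. The last two
paragraphs of the proof of Lemma \ref{lem-quotient} now produce $C_0$.
\end{remark}

\section{Applications}

We deduce the mixed characteristic case of the vanishing conjecture for maps of
Tor \cite[Theorem 4.1]{HM}. The method is that of Hochster and Huneke \cite{HH}.

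\begin{theorem}\label{thm-tor}
Let $A\to S$ be a local map of regular local rings of mixed characteristic that
factors through a module-finite torsion-free extension $R$ of $A$. Then
$\Tor_i^A(M,R)\to\Tor_i^A(M,S)$ is zero for every $A$-module $M$ and every
$i\geq1$.
\end{theorem}

Two more standard facts are needed. First, a balanced big Cohen-Macaulay algebra
over a regular local ring is faithfully flat \cite[(2.1)(d)]{HH}. Second, a local
map $A\to S'$ with $S'$ complete has a Cohen factorization $A\to A'\to S'$: the
ring $A'$ is complete local, $A\to A'$ is flat and local with regular closed
fibre, and $A'\to S'$ is surjective \cite[Theorem 1.1]{AFH}.

\begin{proof}[Proof of Theorem \ref{thm-tor}]
Choose a flat local map from $S$ to a complete regular local ring $S'$ with
algebraically closed residue field, and a Cohen factorization $A\to A'\to S'$.
The ring $A'$ is regular because $A$ is. Since $R$ embeds in a free $A$-module,
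$A'\otimes_AR$ is torsion-free over $A'$, so its minimal primes contract to zero
in $A'$. Let $R'$ be its quotient by a minimal prime contained in the kernel of
$A'\otimes_AR\to S'$. Then $R'$ is a complete local domain, it is a module-finite
extension of $A'$, and it maps onto $S'$.

Let $B\to C$ be given by Theorem \ref{thm-main} for $R'\to S'$. A system of
parameters of $A'$ is also one of $R'$, so $B$ is flat over $A'$ and hence over
$A$. The composite
\[\Tor_i^A(M,R)\to\Tor_i^A(M,S)\to\Tor_i^A(M,C)\]
therefore factors through $\Tor_i^A(M,B)=0$. The ring $C$ is faithfully flat over
$S'$, hence over $S$. So $\Tor_i^A(M,C)=\Tor_i^A(M,S)\otimes_SC$ and the second
map is injective. Thus the first map is zero.
\end{proof}

\begin{remark}
With Remark \ref{rem-charp} in place of Theorem \ref{thm-main}, the same proof
covers the case where $A$ has mixed characteristic and $S$ has characteristic
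$p$. Also, as explained in \cite{HM}, Theorem \ref{thm-tor} formally implies the
mixed characteristic cases of the direct summand theorem, of its derived variant,
and of the pseudo-rationality of direct summands of regular rings. These results
therefore need no perfectoid theory either.
\end{remark}

\begin{thebibliography}{AFH94}

\bibitem[And18]{AndDSC} Y. Andr\'e, \emph{La conjecture du facteur direct},
Publ. Math. IH\'ES \textbf{127} (2018), 71--93.

\bibitem[And20]{AndWF} Y. Andr\'e, \emph{Weak functoriality of Cohen-Macaulay
algebras}, J. Amer. Math. Soc. \textbf{33} (2020), 363--380.

\bibitem[AFH94]{AFH} L. Avramov, H.-B. Foxby and B. Herzog, \emph{Structure of
local homomorphisms}, J. Algebra \textbf{164} (1994), 124--145.

\bibitem[Bha18]{BhaDSC} B. Bhatt, \emph{On the direct summand conjecture and its
derived variant}, Invent. Math. \textbf{212} (2018), 297--317.

\bibitem[Bha20]{BhaCM} B. Bhatt, \emph{Cohen-Macaulayness of absolute integral
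closures}, arXiv:2008.08070.

\bibitem[BS22]{BS} B. Bhatt and P. Scholze, \emph{Prisms and prismatic
cohomology}, Ann. of Math. \textbf{196} (2022), 1135--1275.

\bibitem[BH93]{BH} W. Bruns and J. Herzog, \emph{Cohen-Macaulay rings},
Cambridge University Press, 1993.

\bibitem[\v{C}S24]{CS} K. \v{C}esnavi\v{c}ius and P. Scholze, \emph{Purity for
flat cohomology}, Ann. of Math. \textbf{199} (2024), 51--180.

\bibitem[Dos23]{Dos} G. Dospinescu, \emph{La conjecture du facteur direct
(d'apr\`es Y. Andr\'e et B. Bhatt)}, S\'eminaire Bourbaki, Exp.~1201,
arXiv:2302.00955.

\bibitem[Gab18]{Gab} O. Gabber, \emph{Observations made after the MSRI workshop
on homological conjectures}, notes, 2018.

\bibitem[HM18]{HM} R. Heitmann and L. Ma, \emph{Big Cohen-Macaulay algebras and
the vanishing conjecture for maps of Tor in mixed characteristic}, Algebra Number
Theory \textbf{12} (2018), 1659--1674.

\bibitem[Hoc94]{Hoc} M. Hochster, \emph{Solid closure}, Contemp. Math.
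\textbf{159} (1994), 103--172.

\bibitem[HH95]{HH} M. Hochster and C. Huneke, \emph{Applications of the existence
of big Cohen-Macaulay algebras}, Adv. Math. \textbf{113} (1995), 45--117.

\bibitem[Ma]{MaNote} L. Ma, \emph{A short proof of the direct summand theorem via
the flatness lemma}, \url{https://www.math.purdue.edu/~ma326/DSC.pdf}.

\bibitem[Rob08]{Rob} P. Roberts, \emph{The root closure of a ring of mixed
characteristic}, preprint, 2008.

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project},
\url{https://stacks.math.columbia.edu}.

\end{thebibliography}
\end{document}
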